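\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{A smooth Jewett--Krieger theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

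\begin{abstract}
Let $(X,T,\mu)$ be an invertible ergodic system on a non-atomic Lebesgue
space. A {\it strictly ergodic model} of it is a minimal homeomorphism whose
only invariant probability measure gives a system isomorphic to $(X,T,\mu)$.

It is proved that every such system of finite entropy has a strictly ergodic
model which is a $C^\infty$ diffeomorphism of $\T^3\times S^3$. Finite entropy
is necessary. In particular, there are strictly ergodic smooth Bernoulli
diffeomorphisms of every finite positive entropy. Their entropy can be lowered
over subsets, but over no invariant closed set and no invariant measure.
\end{abstract}

\maketitle

\section{Introduction}

In this paper a {\it topological dynamical system} (t.d.s.) is a homeomorphism
of a compact metric space. It is {\it strictly ergodic} if it is minimal and
has exactly one invariant Borel probability measure.

Huang, Ye and Zhang \cite{HYZ1,HYZ2} showed that every t.d.s. has closed
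subsets of each smaller entropy. For asymptotically $h$-expansive systems such
subsets exist inside any given closed set, and Wang \cite{Wang} has extended
this to all systems of finite entropy. These subsets are in general not
invariant, and they cannot be: by the theorem of Jewett \cite{J} and Krieger
\cite{Kr}, every ergodic system has a strictly ergodic model on a Cantor set.

Smoothness was expected to change the picture. Katok \cite{K1} proved that a
$C^{1+\alpha}$ surface diffeomorphism of positive entropy has horseshoes, so
its entropy can be lowered over invariant sets. He conjectured that in every
dimension a smooth diffeomorphism has ergodic measures of all intermediate
entropies. Behind this lies a question of Herman (see \cite[p.~141]{K1} and
\cite{K2}).

\begin{ques}\label{q1}
Can a smooth diffeomorphism of positive entropy be strictly ergodic?
\end{ques}

B\'eguin, Crovisier and Le Roux \cite{BCL} studied this question for
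homeomorphisms of manifolds, as part of a realization problem. For
diffeomorphisms that problem reads as follows.

\begin{ques}\label{q2}
Which ergodic systems have a strictly ergodic model that is a smooth
diffeomorphism of a closed manifold?
\end{ques}

The earlier results give up at least one of smoothness, minimality and unique
ergodicity.
\begin{enumerate}
\item Herman \cite{He} found a minimal analytic diffeomorphism of positive
entropy, without obtaining unique ergodicity.
\item Rees \cite{Re} found a minimal homeomorphism of $\T^2$ of positive
entropy. In \cite{BCL} such examples are made strictly ergodic, and models on
$\T^2$ are announced for all systems with an irrational eigenvalue. These maps
are only continuous.
\item Every ergodic system of finite entropy is isomorphic to an invariant
measure of a toral automorphism (Lind and Thouvenot \cite{LTh}; see also
\cite{QS}). Such a map has many other invariant measures.
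\item Lin and Tian \cite{LT} recently realized prescribed entropy functions on
a closed face of the simplex of invariant measures of a smooth diffeomorphism,
which disproves Katok's conjecture. The face is carried by a Cantor set, so
these maps are not minimal.
\end{enumerate}

A smooth diffeomorphism of a closed manifold has finite entropy \cite{Ku}. We
answer Question \ref{q2} by showing that there is no other restriction.

\begin{thm}\label{main}
Every invertible ergodic system of finite entropy on a non-atomic Lebesgue
space is isomorphic to $(\T^3\times S^3,F,\nu)$, where $F$ is a minimal
$C^\infty$ diffeomorphism and $\nu$ is its only invariant probability measure.
\end{thm}

This contains a positive answer to Question \ref{q1}, and the example may be
Bernoulli. We do not claim that $\nu$ is a smooth volume. For some systems it
cannot be one \cite{OA}.

As in the method of Anosov and Katok \cite{AK}, the map $F$ is the limit of a
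sequence of small perturbations. Each approximation has a first return map that
preserves the fibres of $\T^2\times Z\to\T^2$, where $Z=S^3\times\T$. Over one
open set the fibre map has a horseshoe, which carries a copy of the given
system. Over another it is the identity, and there small perturbations can
accumulate to any prescribed diffeomorphism isotopic to the identity. The main
difficulty is to recreate such an identity map at every step, out of orbits
that all imitate the given system. Running the horseshoe backwards is of no
use, since the system need not be isomorphic to its inverse. We build instead a
north--south map which is conjugate to its own inverse, and whose fixed points
correspond to periodic orbits following a typical word forwards.

Several ingredients are borrowed. Proposition \ref{plug} is a form of a theorem
of Berger, Gourmelon and Helfter \cite{BGH}. We prove the version that we need,
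using their idea of amplifying eigenvectors in a Lie algebra. Removing
recurrence by a one-sided drift goes back to Wilson's plugs \cite{Wi}.
Prescribing the statistics of an open set by turning unstable directions into
stable ones is reminiscent of Colli and Vargas \cite{CV}.

Section 2 collects facts on first return maps and proves a recoding lemma.
Section 3 treats plugs. In Section 4 plugs are used to prescribe the fibre maps
of a first return map. The inductive step is carried out in Section 5, and
Theorem \ref{main} is proved in Section 6.

\section{Preliminary}

We write $\T=\R/\Z$. Diffeomorphisms are $C^\infty$, and $\Diff(M)$ has the
$C^\infty$ topology, which is completely metrizable when $M$ is closed.
Measures are Borel probability measures, with the weak star topology. Three
classical results will be used.

\begin{enumerate}
\item (Krieger \cite{Kr}) A system as in Theorem \ref{main} is isomorphic to an
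infinite strictly ergodic subshift over a finite alphabet.
\item (The disc theorem \cite[Chapter 8]{Hi}) In a connected oriented manifold
of dimension at least two, an orientation preserving embedding of a finite
disjoint union of closed balls extends to a diffeomorphism isotopic to the
identity.
\item (Cerf \cite{Ce}) A diffeomorphism of the $3$-ball which is the identity
near the boundary is isotopic to the identity through such diffeomorphisms.
\end{enumerate}

\subsection{First return maps}

The following notion records what we need about a first return map and its
perturbations.

\begin{defn}
Let $M'$ and $M$ be closed manifolds of equal dimension. A {\it link} from $M'$
to $M$ consists of an open set $\cU\subseteq\Diff(M')$, called its {\it
domain}, a continuous map $G\mapsto F_G$ from $\cU$ to $\Diff(M)$, a Borel
injection $\iota:M'\to M$ and an open set $\Omega\subseteq M'$, such that
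\begin{enumerate}
\item[(L1)] every forward $F_G$-orbit meets $\iota(M')$ within a time bounded
uniformly on $\cU$, and the first return map to $\iota(M')$ is $\iota
G\iota^{-1}$; we write $r_G(p)$ for the return time of $\iota(p)$;
\item[(L2)] $\Omega$ has full Lebesgue measure, $\iota|_\Omega$ is a smooth
open embedding, and $\iota$ maps null sets to null sets;
\item[(L3)] for each $j\ge1$ the sum $\sum_{i<j}r_G(G^ip)$ is locally constant
on the set $\{(G,p):p\in\Omega,\ G^jp\in\Omega\}$.
\end{enumerate}
\end{defn}

Links can be composed, with $\iota=\iota_1\iota_2$ and
$\Omega=\Omega_2\cap\iota_2^{-1}\Omega_1$. For a $G$-invariant measure $\nu$
put
\[
\widehat\nu=\frac1{\int r_G\,d\nu}\int\sum_{i<r_G(p)}\delta_{F_G^i\iota(p)}\,
d\nu(p).
\]
The map $\nu\mapsto\widehat\nu$ is a bijection onto the $F_G$-invariant
measures. It takes segments to segments and is compatible with composition of
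links.

Let $\cN$ be an open set of measures on $M$. We call a compact set
$\Lambda\subseteq M'$ {\it $\cN$-good} for $G$ if every $G$-invariant $\nu$
carried by $\Lambda$ satisfies $\nu(\Omega)=1$ and $\widehat\nu\in\cN$.

\begin{lem}\label{good}
Let $\Lambda$ be $\cN$-good for $G$. Then there are $\gamma>0$, an open set
$W\supseteq\Lambda$ and a neighbourhood $\cV$ of $G$ such that
$\widehat\nu\in\cN$ whenever $\nu$ is invariant under a map in $\cV$ and
$\nu(W)>1-\gamma$.
\end{lem}
\begin{proof}
Otherwise there are $G_k\to G$ and $G_k$-invariant measures $\nu_k$ with
$\widehat\nu_k\notin\cN$, converging to a $G$-invariant measure $\nu$ carried
by $\Lambda$. For $f\in C(M)$ the function
$(G',p)\mapsto\sum_{i<r_{G'}(p)}f(F_{G'}^i\iota p)$ is bounded. It is
continuous at $(G,p)$ for $p\in\Omega\cap G^{-1}\Omega$, hence for $\nu$-a.e.
$p$. So $\widehat\nu_k\to\widehat\nu\in\cN$, a contradiction.
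\end{proof}

Let $V$ be a manifold and $\tau(t,v)=(t+1,v)$ on $\R\times V$. Let $\Psi$ be a
compactly supported diffeomorphism of $\T\times V$ close to the identity, and
$\widetilde\Psi$ its lift close to the identity. Interpolating along short
geodesics of a product metric, we get a diffeomorphism $\Psi^\flat$ of
$\R\times V$ equal to the identity for $t\le-3$ and to $\widetilde\Psi$ for
$t\ge-2$. Put
\begin{equation}\label{kick}
\tau^\Psi=\Psi^\flat\tau(\Psi^\flat)^{-1}.
\end{equation}
This map agrees with $\tau$ unless $-4\le t\le-1$. An orbit crossing that
region has its class in $\T\times V$ changed by $\Psi$. Moreover,
$\|\tau^\Psi-\tau\|_{C^r}\le C_r\|\Psi-\id\|_{C^r}$ when the right side is
small.

\begin{lem}\label{section}
Let $V$ be closed, $F\in\Diff(M)$, and let $c:(-5,5)\times V\to M$ be an open
embedding with $Fc(t,v)=c(t+1,v)$ for $t<4$. Suppose that every forward orbit
meets $D=c([0,1)\times V)$. Identify $\T\times V$ with $[0,1)\times V$. Then
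the first return map to $D$ is a diffeomorphism $G$ of $\T\times V$. There is a
link with $F_G=F$, $\iota=c|_{[0,1)\times V}$ and $\Omega=\{t\ne0\}$. For
$\Psi$ close to the identity, $F_{\Psi G}$ is obtained from $F$ by replacing
$\tau$ with $\tau^\Psi$ in the chart $c$.
\end{lem}
\begin{proof}
By compactness every orbit meets $D$ with bounded gaps. Each passage through
the chart meets $D$ exactly once, and the class of a point in $\T\times V$ is
constant along a passage. The map from one passage to the next is locally an
iterate of $F$, so $G$ and $G^{-1}$ are smooth. Now (L1) follows from the
properties of \eqref{kick}, and (L2) is clear. For (L3), note that the number
of passages made by an orbit segment with both ends in the interior of $D$ is
stable under perturbation.
\end{proof}

\subsection{Recoding of towers}

Let $\cA$ be a finite alphabet and $\ell:\cA\to\N$ a {\it duration}, extended
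additively to words. We call $\ell$ {\it admissible} if the durations of some
two letters differ by one. For a subshift $Y\subseteq\cA^\Z$ let
$Y^\ell=\{(y,i):y\in Y,\ 0\le i<\ell(y_0)\}$ be the tower over $Y$. We view its
points as tilings of $\Z$, in which a letter $a$ is a tile of length $\ell(a)$.

Let $Y$ be infinite and minimal, and let $N\ge1$. Then $Y$ has a clopen subset
all of whose return times are $N$ or $N+1$. Indeed, take a non-empty clopen set
with return times at least $N^2$, and subdivide each return time by a fixed
rule. We refer to this as {\it cutting} $Y$ into words of length $N$ or $N+1$.

\begin{lem}\label{recode}
Let $Y\subseteq\cA^\Z$ be infinite and strictly ergodic, and let $\ell$ be
admissible. Given $m,P,k_0\in\N$ and $\ep>0$, there are arbitrarily large
$n\in4\N$ with the following property. For any integers $0\le p_1,\dots,p_m\le
P$ there are a subshift $Y'\subseteq(\cA^{mn})^\Z$ and a topological conjugacy
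$Y^\ell\to(Y')^{\ell'}$, where $\ell'(w)=\ell(w)+p_1+\dots+p_m$, such that
\begin{enumerate}
\item each letter of $Y'$ consists of $m$ blocks of length $n$, and each block
begins with a word of $Y$ of length at least $(1-\ep)n$;
\item if each tile of $(Y')^{\ell'}$ is split into tiles of $\cA$, with a gap
of length $p_i$ after the $i$-th block, then the following holds outside a set
of measure less than $\ep$: a point and its image have the same tile at time
$0$ and the same $k_0$ tiles on either side of it, in the same positions.
\end{enumerate}
\end{lem}
\begin{proof}
The tower over $\cA^\Z$ is an irreducible shift of finite type, whose entropy
$\kappa$ satisfies $\sum_ae^{-\kappa\ell(a)}=1$. Its proper subshift $Y^\ell$
has entropy $h<\kappa$ \cite[Corollary 4.4.9]{LM}. The number of words of $Y$
of duration $t$ is at most $e^{(h+o(1))t}$.

Put $q_a=e^{-\kappa\ell(a)}$ and $\ell_*=\sum_aq_a\ell(a)$, so that $q$ has
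entropy $\kappa\ell_*$. If $t/k\to\ell_*$, then at least $e^{(\kappa-o(1))t}$
words in $\cA^k$ have duration exactly $t$. To see this, choose letter
frequencies $q+o(1)$, correct the duration by exchanging $o(k)$ letters as
admissibility allows, and apply Stirling's formula.

Fix a small $\gamma>0$ and a large $N$. Cut $Y$ into words of length $mN$ or
$mN+1$, and divide each into $m$ pieces of length $N$ or $N+1$. Write the
$i$-th piece as $uv$ with $|u|=j=\lfloor(1-\gamma)N\rfloor$. By unique
ergodicity $\ell(v)=(\gamma\bar\ell+o(1))N$ uniformly, where $\bar\ell$ is the
mean of $\ell$ on $Y$. Choose $k=\gamma\bar\ell N/\ell_*+O(1)$ so that
$n=j+k\in4\N$. By the two counts above, for large $N$ there is for each $i$ an
injection $v\mapsto v'\in\cA^k$ with $\ell(v')=\ell(v)-p_i$. Replace $uv$ by
$uv'$ followed by a gap of length $p_i$.

This operation is continuous and invertible, and it leaves the tiles of $u$ in
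place. Hence (1) and (2) hold if $\gamma$ is small and $N$ is large.
\end{proof}

\section{Plugs close to the identity}

Let $V=V_0\times\T$, where $V_0$ is a closed manifold or the product of one
with an open interval. Write $\tau_\eta(u,v)=(u+\eta,v)$ on $\R\times V$. Its
orbit space is $\T\times V$, with {\it phase} $\theta=u/\eta\bmod1$.

A {\it plug of speed $\eta$} in a bounded open interval $I$ is a diffeomorphism
$p$ of $\R\times V$ such that
\begin{enumerate}
\item $p=\tau_\eta$ outside $I\times V$, and $u$ runs from $-\infty$ to
$+\infty$ along every orbit;
\item outside a compact set, $p$ is the time one map of a field
$\rho(u)\partial_u$, where $\rho>0$, $\rho=\eta$ outside $I$, and the {\it
delay} $\int(1/\rho-1/\eta)\,du$ is an integer.
\end{enumerate}
Following orbits from the left of $I$ to its right gives a diffeomorphism of
$\T\times V$, the {\it transition map} of $p$.

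\begin{prop}[cf. \cite{BGH}]\label{plug}
Given $I$, $r$ and $\ep>0$, there is $\eta_0>0$ with the following property.
Let $0<\eta<\eta_0$, and let $\Phi$ be a diffeomorphism of $\T\times V$ joined
to the identity by a compactly supported isotopy. Then $\Phi$ is the transition
map of a plug $p$ of speed $\eta$ in $I$ with $\|p-\id\|_{C^r}<\ep$.
\end{prop}
\begin{proof}
Call a diffeomorphism of $\T\times V$ {\it slow} if, in any given interval and
for all small $\eta'$, it is the transition map of a plug of speed $\eta'$ with
$\rho\equiv\eta'$, and these plugs tend to the identity in $C^r$ as
$\eta'\to0$. Using disjoint intervals, we see that a composition of slow maps
is slow. Below, $\kappa(u)$ is a bump function of integral one, and $\varphi$
is the coordinate of the circle factor of $V$.

\smallskip
{\it Step 1: some slow flows.} Let $\xi$ be a vector field and $f$ a function
on $V$, both with compact support. The time one maps of
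\[
\eta'(\partial_u+\kappa\xi)\qquad\text{and}\qquad
\frac{\eta'}{1-\eta'\kappa f}\,\partial_u
\]
have transition maps $\exp\xi$ and $\exp(f\partial_\theta)$. So these maps are
slow.

Next let $w_\pm=(1\mp\cos2\pi\varphi)\partial_\varphi$ and $a\in
C_c^\infty(\T\times V_0)$. Let $E^t$ be the flow of
$\chi\sin(2\pi\varphi)\partial_\varphi$, where $\chi\in C_c^\infty(V_0)$ equals
one on the projection of the support of $a$. Since
$[\sin(2\pi\varphi)\partial_\varphi,w_\pm]=\pm2\pi w_\pm$, we have
\[
\exp(aw_\pm)=E^{\mp k}\circ\exp(e^{-2\pi k}aw_\pm)\circ E^{\pm k}.
\]
Take $k=\lceil\eta'^{-1/2}\rceil$. The outer factors are realized as above, at
a $C^r$ cost $O(k\eta')$. The middle factor is realized by \eqref{kick},
rescaled by $\eta'$, at a cost $O(\eta'+e^{-2\pi k}\eta'^{-r})$. So
$\exp(aw_\pm)$ is slow.

\smallskip
{\it Step 2: density.} Choose compact sets $K_0\subseteq\operatorname{int}K_1$
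and $K_1\subseteq\operatorname{int}K_2$ in $V_0$ such that the isotopy to
$\Phi$ is supported over $K_0$. Let $\Gamma$ be the group generated by those
flows of Step 1 that are supported over $K_2$. Its elements are slow. Let
$\mathfrak g$ be the set of vector fields on $\T\times V$ whose flows lie in
the $C^\infty$ closure $\overline\Gamma$. By the Trotter formulas for sums and
commutators, $\mathfrak g$ is a closed Lie algebra.

Let $\mathfrak a$ be the set of fields $\xi$ on $V$, supported over $K_2$, with
$a(\theta)\xi\in\mathfrak g$ for all $a\in C^\infty(\T)$. It is an ideal in the
Lie algebra of fields on $V$ supported over $K_2$. Since
$w_++w_-=2\partial_\varphi$, it contains $f\partial_\varphi$ for every $f\in
C^\infty(V_0)$ supported in $\operatorname{int}K_2$. Take such an $f$ equal to
one near $K_1$. Brackets with $f\partial_\varphi$ show that $\mathfrak a$
contains every field supported over $K_1$ with zero mean in $\varphi$. If
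$\xi_0$ is a field on $V_0$ supported in $K_1$, then
\[
[f\sin(2\pi\varphi)\partial_\varphi,\ \cos(2\pi\varphi)\xi_0]
=-2\pi\sin^2(2\pi\varphi)\,\xi_0
\]
lies in $\mathfrak a$ and has mean $-\pi\xi_0$. So $\mathfrak a$ contains all
fields supported over $K_1$.

For a field $\xi$ and a function $g$ on $V$, both supported over $K_1$, we have
\[
[a(\theta)\xi,\ g\partial_\theta]=a\,(\xi g)\,\partial_\theta-a'g\,\xi .
\]
Hence $a\,(\xi g)\partial_\theta\in\mathfrak g$. Every function on $V$
supported over $K_0$ is a finite sum of functions $\xi g$. By Fourier expansion
in $\theta$, the algebra $\mathfrak g$ contains all fields supported over
$K_0$. Approximating the isotopy by products of flows gives
$\Phi\in\overline\Gamma$.

\smallskip
{\it Step 3: conclusion.} Fix a bump function $0\le\beta\le1$ supported in the
left half of $I$ and equal to one on an interval $I'$. The time one maps of
$\rho\partial_u$, where $\rho=\eta(1-\beta)+\eta'\beta$ and $0<\eta'\le\eta$,
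are $O(\eta)$-close to the identity in $C^r$, uniformly in $\eta'$. This
determines $\eta_0$.

Fix $\eta<\eta_0$. By \eqref{kick}, every $\Psi$ supported over $K_2$ and close
enough to the identity is realized at speed $\eta$ in the right half of $I$,
within the allowed error. Choose $\Phi'\in\Gamma$ so that $\Phi\Phi'^{-1}$ is
such a $\Psi$. Choose a very small $\eta'$ for which $\rho$ has integer delay.
Insert in $I'$ a plug of speed $\eta'$ with transition map $\Phi'$, translated
by less than $\eta'$ so that the phases match. The total transition map is
$\Psi\Phi'=\Phi$.
\end{proof}

\section{Prescribing the fibre maps}

From now on $Z=S^3\times\T$, and $\cD$ is the group of diffeomorphisms of $Z$
isotopic to the identity. A {\it family} is a diffeomorphism
\[
G(b,z)=(b,G_bz),\qquad b=(u,y)\in\T^2,\quad z\in Z,
\]
such that $G_b\in\cD$ and the loops $y\mapsto G_{u,y}$ are null-homotopic in
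$\cD$. We call $N\in\cD$ a {\it mode} of $G$ on a non-empty open set
$O\subseteq\T^2$ if $G_b=N$ for all $b\in O$.

\begin{prop}\label{program}
Let $G$ be a family which has the identity as a mode, and let $\cV$ be a
neighbourhood of $G$. Let $m\ge1$ and $J\ge2$. For $1\le j\le J$ let $N_j$ be a
mode of $G$ on $O_j$, and let $K_j\in\cD$.

Then there are $n_0\in\N$, non-empty open sets $O_j'\subseteq\T^2$ and a
neighbourhood $\cW$ of the identity in $\cD$ with the following properties. For
each $n\ge1$ there is a link from $\T^2\times Z$ to itself, with values in
$\cV$. For any $\Psi_1,\dots,\Psi_J\in\cW$ its domain contains a family $G'$,
depending continuously on the $\Psi_j$, such that, with $\widetilde G=F_{G'}$:
\begin{enumerate}
\item $\Psi_j(K_jN_j^n)^m$ is a mode of $G'$ on $O_j'$.

\item $O_j'\times Z\subseteq\Omega$, and for $b'\in O_j'$ we have
$\iota(b',z)=(b,z)$ with $b\in O_j$. Up to its first return, the $\widetilde
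G$-orbit of this point consists of $m$ {\em runs}, each followed by a {\em
pause}. A run has $n$ steps, stays over $O_j$, and acts on $Z$ by $N_j$ at each
step. A pause begins and ends over $O_j$ and acts on $Z$ by $K_j$, except that
the last one acts by $\Psi_jK_j$. The lengths of the pauses and the base points
of the runs do not depend on $z$.

\item $r_{G'}\equiv mn+n_0$. Between consecutive returns, every $\widetilde
G$-orbit makes at least $(m-1)n$ steps over $\bigcup_jO_j$.
\end{enumerate}
If a non-empty open set $\cT\subseteq\T^2\times Z$ and a compact set $B$
contained in a ball of $Z$ are also given, we can arrange in addition that
\begin{enumerate}
\item[(4)] for $b'\in O_1'$, the last pause passes through $\cT$ whenever it
begins with fibre coordinate in $B$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $\cT=\cT_0\times\cT_1$ is a product.

\smallskip
{\it Coordinates.} In the $u$-circle choose disjoint closed arcs in the cyclic
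order
\[
U_1,\ I_1,\ U_2,\ \dots,\ I_{m-1},\ U_m,\ I_0,\ U_*,\ I_m,
\]
with $0\in\operatorname{int}U_1$. In the $y$-circle choose an open arc $\Delta$
which is not dense, and disjoint closed arcs
$\Delta_1,\dots,\Delta_J\subseteq\Delta$. For each $1\le i\le m$ enlarge the
$\Delta_j$ to disjoint closed arcs $\Delta_{i,j}$. We do this so that the gaps
left for different $i$ are disjoint. Thus each $y$ lies in
$\bigcup_j\Delta_{i,j}$ for all $i$ but at most one.

By the disc theorem, after a change of coordinates on $\T^2$ isotopic to the
identity, we have
\[
U_i\times\Delta_{i,j}\subseteq O_j,\qquad U_*\times\Delta_1\subseteq\cT_0,
\qquad G_b=\id\ \text{near each}\ I_i\times\overline\Delta .
\]

\smallskip
{\it The drift.} Let $\eta$ be the reciprocal of a large integer. We perturb
$G$ to
\[
(u,y,z)\mapsto(f(u),y,G_{u,y}z),
\]
where $f$ is the time one map of $\rho(u)\partial_u$. We take $\rho=\eta$,
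except in the following two kinds of places.

Inside $U_i$, and to the right of $0$ if $i=1$, we put
$\rho=\eta(1-(1-\delta_i)\beta_i)$. Here $0\le\beta_i\le1$ is a fixed bump
function, equal to one on an interval, and $\delta_i\in(0,1]$ is chosen so that
the delay is $n$.

Over $I_i\times\Delta$ we use a plug of speed $\eta$, with $V=\Delta\times Z$,
and on $I_i$ we let $\rho$ be the function belonging to that plug. Its
transition map will have the form $(\theta,y,z)\mapsto(\theta,y,L^i_{\theta,y}
z)$, where $L^i:\T\times\Delta\to\cD$ is homotopic to the constant map $\id$
with compact support.

By Proposition \ref{plug} we can fix $\eta$ so small that, for every $n$ and
every choice of the $L^i$, such a perturbation exists and lies in a prescribed
neighbourhood of $G$. All delays are integers. So from one end of an arc $U_i$
or $I_i$ to the other, both $y$ and the phase $\theta=u/\eta\bmod1$ are
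preserved. Every orbit goes once around the $u$-circle in exactly $mn+n_0$
steps, where $n_0$ does not depend on $n$.

\smallskip
{\it The section.} The loops $y\mapsto G_{u,y}$ are null-homotopic. Hence there
is a smooth map $(t,y)\mapsto c_{t,y}\in\cD$, $|t|<5$, with
\[
c_{t+1,y}=G_{\eta t,y}\,c_{t,y},\qquad c_{t,y}=\id\ \text{for $t$ near}\ 1/2.
\]
Apply Lemma \ref{section} to the chart $c(t,y,z)=(\eta t,y,c_{t,y}z)$. The
return map $G'_0$ preserves $(\theta,y)$. Each loop
$y\mapsto(G'_0)_{\theta,y}$ is a pointwise product of null-homotopic loops, so
$G_0'$ is a family.

\smallskip
{\it The choice of the plugs.} Let $\theta$ be close to $1/2$ and
$y\in\Delta_j$. In each $U_i$ choose a point of phase $\theta$ to the left of
the support of $\beta_i$, depending continuously on $\theta$. For $i=1$ take
$\eta\theta$. The $i$-th run consists of the $n$ steps starting there.

The delay in $U_i$ only adds $n$ steps with fibre map $N_j$. So for $i<m$ the
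following pause acts on $Z$ by $W''L^i_{\theta,y}W'$. Here $W',W''\in\cD$
depend smoothly on $(\theta,y)$, and not on $n$. The same holds for $i=m$, with
$L^0$ included in $W'$.

First choose $L^0$ so that, for one value of $(\theta,y)$ with $y$ interior to
$\Delta_1$, the set $B$ is carried into $\cT_1$ at some step over $U_*$. This
is possible by the disc theorem, and it persists for nearby $(\theta,y)$. Then
choose small disjoint closed discs in the $(\theta,y)$-torus, one for each $j$,
the first one around that value. On the $j$-th disc put
$L^i_{\theta,y}=W''^{-1}K_jW'^{-1}$ for $1\le i\le m$. Since discs are
contractible, these maps extend to $\T\times\Delta$ as required. Let $O'_j$ be
a smaller open disc inside the $j$-th one. Then $(K_jN_j^n)^m$ is a mode of
$G'_0$ on $O_j'$.

Finally, for $\Psi_j$ close to the identity, cut off to obtain a fibre
preserving map $\Psi$ close to the identity and equal to $\Psi_j$ over $O'_j$.
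Put $G'=\Psi G_0'$. The modification \eqref{kick} takes place inside the chart
$c$, which does not depend on $n$. So $\cW$ can be chosen independently of $n$.
Properties (1), (2) and (4) hold by construction, and (3) follows from the
choice of the arcs $\Delta_{i,j}$.
\end{proof}

\section{The inductive step}

Fix an infinite strictly ergodic subshift $(X,T)$ with invariant measure $\mu$.
Put $M=\T^3\times S^3$, with a Riemannian distance $d$.

\subsection{Horseshoe modes}

Points of $S^3$ are written $(x,s)$, where $x\in S^2$ and $s\in[-1,1]$ is the
height. Points of $Z$ are written $(x,s,\varphi)$. Fix a chart of $S^2$
containing $Q=[0,1]^2$, and put $Z_0=\{\varphi\ne1/2\}\subseteq Z$. A
diffeomorphism of $Z$ is {\it skew} if it covers a diffeomorphism of $S^3$. A
diffeomorphism of $S^3$ also denotes its product with the identity of $\T$.

\begin{defn}
A skew map $H\in\cD$ is a {\it horseshoe map} with alphabet $\cA$, width
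$\delta$ and twist $\omega$ if $\omega$ is a diffeomorphism of $\T$ fixing $0$
and the following hold.
\begin{enumerate}
\item[(H1)] $H$ maps $\{s\ge c\}$ into itself for every $|c|\le\delta$.
\item[(H2)] There are $\lambda>1$ and two collections $(I_a)_{a\in\cA}$,
$(I'_a)_{a\in\cA}$, each consisting of disjoint closed intervals of length
$1/\lambda$ in $(0,1)$, such that
\[
H(x,s,\varphi)=(h_ax,s,\omega(\varphi))\qquad\text{for }x\in Q_a,\
|s|\le\delta .
\]
Here $Q_a=I_a\times[0,1]$, and $h_a$ is the affine map with linear part
$\operatorname{diag}(\lambda,1/\lambda)$ taking $Q_a$ onto $[0,1]\times I_a'$.
\end{enumerate}
\end{defn}

We call the $Q_a$ {\it boxes}. For a word $w$, the points whose itinerary
begins with $w$ form a rectangle $Q_w$, on which the composition $h_w$ of the
$h_a$ is defined. Let $e:\cA^\Z\to Q$ be the usual coding of the horseshoe. The
width can always be decreased.

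\begin{defn}
A {\it stage} consists of
\begin{enumerate}
\item a link from $\T^2\times Z$ to $M$, and a family $G$ in its domain which
has the identity as a mode;
\item a horseshoe map $H$ which is a mode of $G$ on a set $O$ with $O\times
Z_0\subseteq\Omega$, and a point $b\in O$;
\item a subshift $Y\subseteq\cA^\Z$ and a topological conjugacy $X\to Y^\ell$.
\end{enumerate}
Here $\ell(a)$ is the value of $r_G$ on $\{b\}\times
Q_a\times\{0\}\times\{0\}$, which is constant by (L3). We require $\ell$ to be
admissible. The stage is {\it untwisted} if $\omega=\id$.
\end{defn}

A stage determines the diffeomorphism $F=F_G$ of $M$ and the map
\[
\pi:X\cong Y^\ell\to M,\qquad\pi(y,i)=F^i\iota(b,e(y),0,0).
\]
This map is a continuous injection, and $\pi T=F\pi$.

\begin{lem}\label{start}
There is an untwisted stage.
\end{lem}
\begin{proof}
Cut $X$ into words of length $20$ or $21$. Let $\cA$ be the set of all words of
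these two lengths, $\ell$ the length, and $Y\subseteq\cA^\Z$ the resulting
subshift. By the disc theorem there is a height preserving isotopy $h^t$ of
$S^3$ from the identity to a map $h^1$ satisfying (H2).

Choose a smooth function $\beta:\T^2\to[0,1]$ equal to $1$ on an open set $O$
and to $0$ on another. Choose a smooth $\chi:S^3\to[0,1]$ equal to $\ell(a)-20$
on $Q_a\times[-\delta,\delta]$. On $V=\T^2\times S^3$ let
$g(b,z)=(b,h^{\beta(b)}z)$. Consider the suspension flow of $g$ with roof
$20+\beta(b)\chi(z)$. Its phase space is diffeomorphic to $M$, since $g$ is
isotopic to the identity. Let $F$ be the time one map.

Apply Lemma \ref{section}, where $c(t,v)$ is the image of $v$ under the flow at
time $t-1/2$. In the coordinate $\varphi=t-1/2$ the return map is
\[
G(b,z,\varphi)=(b,\ h^{\beta(b)}z,\ \varphi-\beta(b)\chi(z)).
\]
This is a family with the required modes. The return time on the box $Q_a$ is
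$\ell(a)$, and $\Omega=\T^2\times Z_0$.
\end{proof}

The next lemma passes from one stage to another.

\begin{lem}\label{transfer}
Let a stage, $\ep>0$ and $m\ge1$ be given. Let $K=k\times\jmath\in\cD$ be a
product map such that $k$ is the identity on $\{s=0\}$. Put
$\varphi_*=\jmath(0)$, and assume that $\varphi_*\ne1/2$,
$\jmath(\varphi_*)=0=\jmath^m(0)$ and $\omega(\varphi_*)=\varphi_*$. Assume
also that
\begin{enumerate}
\item[$(*)$] for $x\in\bigcup_aQ_a$, the points $\iota(b,x,0,0)$ and
$\iota(b,x,0,\varphi_*)$ have equal return times, and their $F$-orbits stay
$\ep/2$-close until they return.
\end{enumerate}
Apply Proposition \ref{program} with $N_1=H$ and $K_1=K$, where $O_1\ni b$ and
$\cV$ are small enough, and so that the identity is again a mode. Then there
are arbitrarily large $n\in4\N$ for which the following holds.

Suppose that $\Psi_1$ is a product map, and that $H'=\Psi_1(KH^n)^m$ is a
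horseshoe map with boxes $Q_w$ and branches $h_w$, $w\in\cA'\subseteq\cA^{mn}$.
Suppose that $\cA'$ contains every word whose $m$ blocks each begin with a word
of $Y$ of length at least $(1-\ep)n$. Then the composed link, $G'$, $H'$ and
any $b'\in O_1'$ belong to a stage whose embedding $\pi'$ satisfies
\[
\mu\{d(\pi,\pi')>\ep\}<\ep .
\]
\end{lem}
\begin{proof}
By Proposition \ref{program} (2), $O_1'\times Z_0$ lies in the set $\Omega$ of
the composed link. Put $F'=F_{\widetilde G}$. Follow the $\widetilde G$-orbit
corresponding to $(b',x,0,0)$, where $x\in Q_w$. During the runs we have $s=0$
and $\varphi\in\{0,\varphi_*\}$, and $x$ follows the word $w$. By (L3) and
$(*)$, if $O_1$ and $\cV$ are small, a step from the box $Q_a$ takes $F'$-time
$\ell(a)$.

Consider the $i$-th pause, with its starting point varying in the connected set
$S^3\times\{\varphi\}$ over a fixed base point. Both ends of the pause stay in
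$\Omega$. So by (L3) it takes a constant $F'$-time $p_i$. By (L1), the $p_i$
have a bound $P$ independent of $n$ and of the $\Psi_j$. The new duration is
therefore $\ell'(w)=\ell(w)+p_1+\dots+p_m$. It is admissible for large $n$,
because the last letter of $w$ can be chosen freely.

Take $n$ and $Y'$ from Lemma \ref{recode}, with $k_0$ large. By part (1) of
that lemma $Y'\subseteq(\cA')^\Z$, and we obtain a stage. For a point of $X$ as
in part (2), its two images have the form
\[
F^i\iota(b,x,0,0)\quad\text{and}\quad F'^i\iota(b_1,x_1,0,\varphi),
\qquad i<\max\ell .
\]
Here $x$ and $x_1$ lie in the same box, $|x-x_1|\le2\lambda^{-k_0}$, $b_1\in
O_1$ and $\varphi\in\{0,\varphi_*\}$. By $(*)$ and continuity these images are
$\ep$-close if $k_0$ is large and $O_1$ and $\cV$ are small.
\end{proof}

Condition $(*)$ is trivial when $\jmath=\id$.

\subsection{Making all orbits typical}

\begin{prop}\label{step}
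Let an untwisted stage $(F,\pi)$ be given. Let $\cV_0$ be a neighbourhood of
$F$, $\cN$ a convex open neighbourhood of $\pi_*\mu$, $\cO\subseteq M$ a
non-empty open set, and $\ep>0$. Then there is an untwisted stage $(F',\pi')$
such that
\begin{enumerate}
\item $F'\in\cV_0$;
\item every $F'$-invariant measure lies in $\cN$;
\item $\mu\{d(\pi,\pi')>3\ep\}<3\ep$;
\item $\pi'(X)$ meets $\cO$.
\end{enumerate}
\end{prop}
\begin{proof}
We apply Proposition \ref{program} and Lemma \ref{transfer} three times. Each
time $\cV$ is taken so small that the new diffeomorphism of $M$ lies in the
interior of $\cV_0$. This gives (1) and (3). ``Good'' means $\cN$-good for the
current composed link and family.

\smallskip
{\bf Step 1: a smaller horseshoe and two periodic balls.}

The set $\{b\}\times e(Y)\times\{0\}\times\{0\}$ is good, since its only
invariant measure corresponds to $\pi_*\mu$. Let $\gamma$, $W$ and $\cV$ be
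given by Lemma \ref{good}. Choose $O_1\ni b$, a width $\delta<1/4$ of $H$, and
$k_0$, such that $W$ contains all points $(b_1,x,s,\varphi)$ with
\[
b_1\in O_1,\qquad\operatorname{dist}(x,e(Y))\le2\lambda^{-k_0},\qquad
|s|,|\varphi|\le\delta .
\]
Decreasing $\ep$, we may assume that $\ep<\gamma/2$.

By (L2), Lebesgue almost every point of $M$ lies on the $F$-orbit of a point of
$\iota(\Omega)$. So, after shrinking $\cV$, there is a non-empty open set $\cT$
such that the $F_{\widetilde G}$-orbit of $\iota(p)$ meets $\cO$ for all
$p\in\cT$ and $\widetilde G\in\cV$.

Fix a letter $a$ and put $q_0=e(a^\infty)$. For $q$ near $q_0$ choose a height
preserving diffeomorphism $K_q$ of $S^3$, isotopic to the identity and
depending continuously on $q$, such that
\begin{itemize}
\item $K_q$ is the identity for $|s|\le\delta/4$;
\item for $\delta/2\le|s|\le\delta$ and $x$ near $q$, it rotates $x$ about $q$
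through a right angle.
\end{itemize}
Apply Proposition \ref{program} with $m=1$, with the pairs
$(N_j,K_j)=(H,K_{q_0}),(\id,\id)$, and with $\cT$ and
$B=Q\times\{0\}\times\{0\}$. Take $\Psi_2=\id$, and let $n$ be large as in
Lemma \ref{transfer}.

Let $\cA_1$ be the set of words in $\cA^n$ that contain a word of $Y$ of length
at least $(1-\ep)n$. The neighbourhood $\cW$ does not depend on $n$. So for
large $n$ there is $w_0\in\cA_1$ which begins and ends with so many letters $a$
that $q=e(w_0^\infty)$ satisfies $K_qK_{q_0}^{-1}\in\operatorname{int}\cW$.

Let $S(x,s)=(x,s+\psi(x)\beta(s))$. Here $\psi\ge0$ is smooth and vanishes
exactly on $\bigcup_{w\in\cA_1}h_w(Q_w)$. The smooth function $\beta$ is
positive for $|s|<\delta/4$ and zero elsewhere. Take $\psi$ so small that
$\Psi_1=SK_qK_{q_0}^{-1}\in\cW$. The new mode is
\[
C=SK_qH^n .
\]
It is an untwisted horseshoe map with alphabet $\cA_1$ and width $\delta/4$, so
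Lemma \ref{transfer} gives a stage. Let $b_1$ be its base point. The map $C$
has three further properties.

\begin{enumerate}
\item[(C1)] Let $\bar s$ be the height truncated to $[-\delta/5,\delta/5]$.
Then $\bar s\circ C\ge\bar s$. If $|s|<\delta/5$, equality holds only when
$x\in\bigcup_{w\in\cA_1}Q_w$.

\item[(C2)] There are closed balls $B^\pm\subseteq
Q_{w_0}\times\{\delta/2<\pm s<\delta\}$ such that $B^\pm\times\T$ is
$C$-invariant, $C$ preserves $\varphi$ on it, and $C^4$ is the identity on it.

\item[(C3)] The set $\{b_1\}\times\Lambda_1$ is good, where
$\Lambda_1=\bigcup_{w\in\cA_1}Q_w\times[-\delta,\delta]\times[-\delta,\delta]$.
\end{enumerate}

The inequality in (C1) follows from (H1). If equality holds and $|s|<\delta/5$,
then $H^n$ does not change $s$ and the image lies in some
$h_w(Q_w)\times\{s\}\times\T$. Since $H^n$ is injective, $x\in Q_w$.

For (C2), the point $q$ is interior to $Q_{w_0}$. Near
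$\{(q,\pm3\delta/4)\}\times\T$ the map $C$ preserves $s$ and $\varphi$. It acts
on $x$ by an affine map which fixes $q$ and has linear part
\[
\begin{pmatrix}0&-1\\1&0\end{pmatrix}
\begin{pmatrix}\lambda^n&0\\0&\lambda^{-n}\end{pmatrix}.
\]
The square of this matrix is minus the identity. Take for $B^\pm$ small
invariant ellipsoids.

For (C3), a run starting in $\Lambda_1$ makes at least $(1-\ep)n-2k_0$ steps in
$W$. So if $\nu$ is $C$-invariant and carried by $\Lambda_1$, the corresponding
$\widetilde G$-invariant measure gives $W$ mass at least
$((1-\ep)n-2k_0)/(n+n_0)$. This exceeds $1-\gamma$ for large $n$. Now apply
Lemma \ref{good}.

Finally, let $x$ lie in a box of $C$. By Proposition \ref{program} (4), the
orbit in $M$ corresponding to $(b_1,x,0,0)$ meets $\cO$. By compactness and
(L2), this stays true when $b_1$ and the family are slightly perturbed. We
shrink the set $O$ of the new stage and the domain of its link accordingly. By
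Proposition \ref{program} (2), the embeddings produced in Steps 2 and 3 pass
through such points. This will give (4).

\smallskip
{\bf Step 2: two modes with only typical measures.}

We first choose two diffeomorphisms $k$ and $P$ of $S^3$.

Let $k$ be isotopic to the identity and equal to it on $\{|s|\le\delta/10\}$,
with
\begin{equation}\label{k}
\bar s\circ k\ge\bar s,\qquad k\{s\ge\delta/5\}\subseteq B^+,\qquad
k^{-1}\{s\le-\delta/5\}\subseteq B^- .
\end{equation}
To construct it on the upper hemisphere, push points up along meridians until
$\{s\ge\delta/5\}$ lies in a small polar cap. Then move this cap into $B^+$ by
an isotopy supported in $\{s>\delta/4\}$. On the lower hemisphere construct
$k^{-1}$ in the same way.

By the disc theorem, there are new spherical coordinates on $S^3$ with the
following property. The complement of two points $o_\pm$ is identified with
$\R\times S^2$, the translation $\tau$ extends to a north--south diffeomorphism
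with fixed points $o_\pm$, and $S^3\setminus\operatorname{int}B^+$ lies in
$(0,1)\times S^2$. In particular $o_\pm\in B^+$. Let $P$ be the time one map of
$\rho_0(t)\partial_t$, where $\rho_0\ge0$ equals $1$ outside $[4,7]$ and
vanishes exactly on $[5,6]$.

Apply Lemma \ref{good} to (C3), obtaining new $\gamma$, $W$ and $\cV$. Apply
Proposition \ref{program} with $m=1$ and the pairs
\[
(N_j,K_j)=(C,k),\ (C,P),\ (\id,\id).
\]
Here $O_1=O_2\ni b_1$ is so small that $O_1\times\Lambda_1\subseteq W$. Take
$\Psi_3=\id$. Fix $n\in4\N$ as in Lemma \ref{transfer}, with
$n/(n+n_0)>1-\gamma$. Fix points $b_j'\in O'_j$ for $j=1,2$.

We claim that $PC^n$ has arbitrarily small perturbations smoothly conjugate to
$\tau\times\id$. By (C2), the map $C^n$ is supported in $E\times\T$ for a ball
$E\subseteq(0,1)\times S^2$. It is isotopic to the identity with support in
$E\times\T$. Indeed, Cerf's theorem applies to the diffeomorphism of $E$ that
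it covers. The remaining circle maps can be lifted to $\R$, with lifts equal to
the identity near $\partial E$, and then deformed linearly.

Thus an orbit of $PC^n$ crossing $[0,1)\times S^2\times\T$ undergoes a
transition map isotopic to the identity. Replace $\rho_0$ by
$\rho_0+\eta\beta_0$, where $\eta$ is small and $\beta_0$ is a bump function
supported in $(4,7)$ and equal to one on $[5,6]$. By Proposition \ref{plug},
with $V=S^2\times\T$, insert a plug inside $(5,6)$ for which the total
transition map from $t=-\infty$ to $t=+\infty$ is the identity. The resulting
map $R_0$ is as close to $PC^n$ as we wish. The limit
\[
\Theta=\lim_{i\to\infty}R_0^i\circ(\tau\times\id)^{-i}
\]
stabilizes on compact sets and conjugates $\tau\times\id$ to $R_0$. It is the
identity near $t=-\infty$ and a power of $\tau\times\id$ near $t=+\infty$. So
it extends to a diffeomorphism of $Z$ which fixes $\{o_\pm\}\times\T$
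pointwise. The claim is proved.

Let $\omega$ be conjugate to the time $t$ map of
$\sin(2\pi\varphi)\partial_\varphi$, with fixed points $0$ and
$\varphi_*\in(0,\delta)$. There is an orientation preserving involution
$\jmath$ of $\T$ which exchanges $0$ and $\varphi_*$ and satisfies
$\jmath\omega\jmath=\omega^{-1}$. Put
\[
H_1=(k\times\omega)C^n,\qquad R=\Theta(\tau\times\omega)\Theta^{-1}.
\]
If $R_0$ is close to $PC^n$ and $t>0$ is small, these are the modes given by
suitable $\Psi_1,\Psi_2$ arbitrarily close to the identity. The map $H_1$ is a
horseshoe map with alphabet $\cA_1^n$, width $\delta/10$ and twist $\omega$. So
Lemma \ref{transfer} gives a stage with base point $b_1'$.

We make these choices in the following order. First take $\varphi_*$ so small
that $(*)$ holds for all families close to the one with $\Psi_1=\Psi_2=\id$.
This is possible by (L2), (L3) and compactness. Then choose $R_0$ and $t$. In
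this way the new stage satisfies $(*)$.

The map $(t,x)\mapsto(-t,\bar x)$, where $x\mapsto\bar x$ is a reflection of
$S^2$, extends to an involution $J_0$ of $S^3$. It is isotopic to the identity
and reverses $\tau$. So $J_R=\Theta(J_0\times\jmath)\Theta^{-1}$ is an
involution in $\cD$, and
\begin{equation}\label{reverse}
J_RRJ_R=R^{-1}.
\end{equation}

We now show that $\{b_1',b_2'\}\times Z$ is good. Since $\cN$ is convex, it
suffices to consider an ergodic measure $\nu$ of $H_1$ or of $R$. We check that
\begin{equation}\label{inside}
C^iz\in\Lambda_1\qquad\text{for $0\le i<n$ and $\nu$-a.e. }z .
\end{equation}
For $R$ this is clear, since $\nu$ is carried by
$\{o_\pm\}\times\{0,\varphi_*\}$ and $o_\pm\in B^+$.

For $H_1$, the function $\bar s$ does not decrease under any of the factors $C$
and $k\times\omega$. So it is a.e. equal to a constant, along all intermediate
steps. There are three cases.
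\begin{itemize}
\item If the constant is $\delta/5$, then $H_1z\in B^+\times\T$ a.e. by
\eqref{k}. So $\nu$ is carried by $B^+\times\T$.
\item If it is $-\delta/5$, then $H_1^{-1}z\in B^-\times\T$ a.e. by \eqref{k}
and (C2). So $\nu$ is carried by $B^-\times\T$.
\item Otherwise, by (C1), all the points $C^iz$ have $|s|<\delta/5$ and lie
over the boxes of $C$.
\end{itemize}
In each case $C$ preserves $\varphi$ along these orbits. The $\varphi$-marginal
of $\nu$ is therefore $\omega$-invariant, hence carried by $\{0,\varphi_*\}$.
This proves \eqref{inside}.

By \eqref{inside}, the measure $\delta_{b_j'}\times\nu$ is carried by $\Omega$,
and the corresponding $\widetilde G$-invariant measure gives $W$ mass at least
$n/(n+n_0)>1-\gamma$. Lemma \ref{good} shows that $\{b_1',b_2'\}\times Z$ is
good.

\smallskip
{\bf Step 3: a new identity mode.}

Apply Lemma \ref{good} to $\{b_1',b_2'\}\times Z$, obtaining new $\gamma$, $W$
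and $\cV$. Choose an even $m>2/\gamma$. Apply Proposition \ref{program} with
the pairs
\[
(N_j,K_j)=(H_1,\id\times\jmath),\ (R,J_R),
\]
where $O_j\ni b_j'$ and $O_j\times Z\subseteq W$. Take $\Psi_1=\Psi_2=\id$. The
new modes are
\[
H'=\bigl((\id\times\jmath)H_1^n\bigr)^m\qquad\text{and}\qquad(J_RR^n)^m .
\]
The second is the identity by \eqref{reverse}. The first is a horseshoe map
with twist $(\jmath\omega^n)^m=\id$. So for suitable large $n$, Lemma
\ref{transfer} gives an untwisted stage $(F',\pi')$.

By Proposition \ref{program} (3), {\it every} $\widetilde G$-invariant measure
gives $W$ mass at least $(m-1)n/(mn+n_0)$. This exceeds $1-\gamma$ for large
$n$. Lemma \ref{good} now gives (2).
\end{proof}

\section{The answers to Questions \ref{q1} and \ref{q2}}

\begin{proof}[Proof of Theorem \ref{main}]
By Krieger's theorem we may assume that the system is an infinite strictly
ergodic subshift $(X,T,\mu)$. Fix a metric on $X$, a metric on the space of
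measures on $M$, a complete metric on $\Diff(M)$, and a base $(\cO_n)_{n\ge1}$
of non-empty open subsets of $M$.

We construct untwisted stages $(F_n,\pi_n)$ and closed neighbourhoods $\cV_n$
of $F_n$. Start with Lemma \ref{start} and any $\cV_1$. Given the $n$-th stage,
choose $\gamma_n\in(0,1)$ such that points of $X$ at distance at least $1/n$
have $\pi_n$-images at distance at least $\gamma_n$. Put
\[
\ep_n=2^{-n-2}\min_{k\le n}\gamma_k .
\]
Choose a convex open neighbourhood $\cN_n$ of $(\pi_n)_*\mu$ of diameter less
than $1/n$. For $n\ge2$ we also require that each of its members gives
$\cO_{n-1}$ positive mass. This is possible because $\pi_n(X)$ meets
$\cO_{n-1}$ and $\mu$ has full support.

Proposition \ref{step} gives an untwisted stage with $F_{n+1}$ in the interior
of $\cV_n$, such that all $F_{n+1}$-invariant measures lie in $\cN_n$,
$\pi_{n+1}(X)$ meets $\cO_n$, and
\begin{equation}\label{close}
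\mu\{d(\pi_n,\pi_{n+1})>\ep_n\}<\ep_n .
\end{equation}
Having all invariant measures in a given open set is an open condition on a
diffeomorphism. So we can choose $\cV_{n+1}\subseteq\cV_n$, of diameter less
than $2^{-n}$, such that every member of $\cV_{n+1}$ has all its invariant
measures in $\cN_n$.

The maps $F_n$ converge to a $C^\infty$ diffeomorphism $F\in\bigcap_n\cV_n$.
Its invariant measures lie in every $\cN_n$. Hence there is exactly one, say
$\nu$, and $\nu$ has full support. Every non-empty closed invariant set carries
$\nu$, so $F$ is minimal.

By \eqref{close} and the Borel--Cantelli lemma, there is an invariant Borel set
$X_0$ of full measure such that, for $x\in X_0$, we have
$d(\pi_nx,\pi_{n+1}x)\le\ep_n$ for all large $n$. So $\pi=\lim_n\pi_n$ exists
on $X_0$. Since $\pi_nT=F_n\pi_n$, we get $\pi T=F\pi$, and therefore
$\pi_*\mu=\nu$. If $x\ne x'$ are in $X_0$, then for large $n$
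\[
d(\pi x,\pi x')\ge\gamma_n-2\sum_{k\ge n}\ep_k\ge\gamma_n/2>0 .
\]
Thus $\pi$ is a Borel injection on $X_0$, and hence an isomorphism of
$(X,T,\mu)$ onto $(M,F,\nu)$.
\end{proof}

\begin{cor}\label{bernoulli}
For each $0<h<\infty$ there is a strictly ergodic $C^\infty$ diffeomorphism $F$
of $\T^3\times S^3$ of topological entropy $h$ whose invariant measure is
Bernoulli. Every invariant measure and every non-empty closed invariant set of
$F$ has entropy $h$, and every non-trivial topological factor has positive
entropy.
\end{cor}
\begin{proof}
Apply Theorem \ref{main} to a Bernoulli shift of entropy $h$, and use the
variational principle. The image of $\nu$ in a non-trivial topological factor
has full support, so it is not a point mass. It has positive entropy because
Bernoulli shifts have completely positive entropy.
\end{proof}

\begin{rem}
A $C^\infty$ diffeomorphism is asymptotically $h$-expansive \cite{Bu}. By
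\cite{HYZ1,HYZ2}, the maps of Corollary \ref{bernoulli} are therefore
hereditarily lowerable and D-hereditarily lowerable. So even for smooth
Bernoulli systems, the subsets over which entropy is lowered cannot be taken
closed and invariant.
\end{rem}

\begin{rem}
By \cite{K1}, Theorem \ref{main} fails on surfaces. We do not know whether it
holds in dimensions three to five, or for real analytic maps. We also do not
know whether a uniquely ergodic smooth diffeomorphism of positive entropy can
preserve a smooth volume.
\end{rem}

\end{document}
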